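\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks,hypertexnames=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PHYM}{$\mathbf P$HYM}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sO}{\mathscr O}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar\partial}
\newcommand{\rd}{\mathrm d}
\newcommand{\steps}{\setcounter{step}{0}}
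\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\title{A Kobayashi--Hitchin correspondence for parabolic sheaves over asymptotically cylindrical K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a parabolic reflexive sheaf over the compactification of an asymptotically cylindrical K\"ahler manifold admits an adapted projectively Hermitian Yang--Mills metric if and only if it is polystable.
At infinity the sheaf may be strictly semistable and singular.
For a bundle at infinity with trivial weights, the metric converges exponentially if that bundle is polystable and degenerates at a polynomial rate otherwise.
In complex dimension two we obtain a bijection between polystable parabolic bundles and finite energy instantons.
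\end{abstract}

{\small\noindent
\textbf{Keywords:} \textit{Hermitian Yang--Mills metrics, reflexive sheaves, parabolic structures, cylindrical ends}\\
\textbf{MSC2020:} 53C07; 14J60, 32Q15}

\section{Introduction}

This article determines which reflexive sheaves over an asymptotically cylindrical (ACyl) K\"ahler manifold carry a projectively Hermitian Yang--Mills (\PHYM) metric with prescribed exponential growth rates.

Over a compact K\"ahler manifold the criterion is $\mu$--polystability.
This is due to Narasimhan and Seshadri \cite{NS}, Donaldson \cite{D85} and Uhlenbeck and Yau \cite{UY} for bundles, and to Bando and Siu \cite{BS} for reflexive sheaves.

The end of an ACyl K\"ahler manifold $V$ is modelled on $\R_+\times S^1\times D$, and adding $D$ at infinity gives a compact complex manifold $Z$.
Following work of Guo \cite{Guo}, Owens \cite{Owens} and S\'a Earp \cite{SE}, Jacob and Walpuski \cite[Theorem 1.1]{JW} proved that a reflexive sheaf $\sE$ has an asymptotically translation-invariant \PHYM\ metric if it is asymptotic to a \emph{$\mu$--stable vector bundle} $\sE_D$.
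Mochizuki \cite{M} later extended Simpson's existence theorem \cite{S} to a class of manifolds of infinite volume.
His result takes as input an approximate solution which is analytically stable.
Zhang \cite{Zh} found an algebraic criterion, stability with respect to a pair of classes, for bundles whose restriction to $D$ is \emph{polystable}.
He treats divisors with ample normal bundle, and gives a counterpart for surfaces with $c_1(N_D)=0$.

\paragraph{Main result}

We make no assumption on $\sE_D$, and we allow a parabolic structure along $D$, which accounts for holonomy around $S^1$.
The slope of a parabolic sheaf over the truncated manifold $\{\ell\le T\}$ is asymptotically affine in $T$.
Its two coefficients define slopes $\mu_D$ and $\mu_V$.
We call $\sE$ \emph{stable} if the graded pieces of $\sE_D$ are $\mu$--semistable of equal slope, and every proper saturated subsheaf with the same $\mu_D$ has smaller $\mu_V$.
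A metric is \emph{adapted} if the sections of weight $\alpha$ are bounded by $e^{-\alpha\ell+o(\ell)}$.
Section~\ref{Sec_ACyl} has the precise definitions.

\begin{theorem}\label{Thm_Main}
Let $V=Z\setminus D$ be an ACyl K\"ahler manifold of dimension $n\ge2$ and let $\sE$ be a parabolic reflexive sheaf over $(Z,D)$.
There is an adapted metric $H$ on $\sE$ with
\[
 K_H:=i\Lambda F_H-\frac{\tr(i\Lambda F_H)}{\rk\sE}\cdot\mathrm{id}=0
\]
if and only if $\sE$ is polystable. In this case:
\begin{enumerate}
\item Given its determinant, $H$ is unique up to automorphisms of $\sE$, and unique if $\sE$ is stable.
\item Local sections $\sigma$ of $\sE^\alpha$ satisfy $|\sigma|_H=O(\ell^ce^{-\alpha\ell})$ for some constant $c$.
\item $|F_H|\in L^2_{\rm loc}(V)$. If $n=2$, then the trace-free part $F_H^\circ$ is in $L^2(V)$.
\end{enumerate}
\end{theorem}

The factor $\ell^c$ cannot be removed.

\begin{theorem}\label{Thm_Dichotomy}
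Suppose that $\sE$ is polystable, all weights vanish and $\sE_D$ is locally free.
Let $H$ be an adapted \PHYM\ metric, and let $\bar H$ be a metric with the same determinant which is smooth across $D$.
\begin{enumerate}
\item If $\sE_D$ is $\mu$--polystable, then $H$ converges exponentially, with all derivatives, to the pullback of a \PHYM\ metric on $\sE_D$.
\item Otherwise $N(L):=\sup_{\ell=L}|\log\bar H^{-1}H|$ satisfies $0<\limsup_{L\to\infty}N(L)/\log L<\infty$.
\end{enumerate}
\end{theorem}

The manifolds and sheaves of \cite{JW} compactify (Appendix~\ref{Sec_Compactification}), and so we obtain the sharp form of their theorem.

\begin{cor}\label{Cor_JW}
Let $\sE$ be a reflexive sheaf asymptotic, in the sense of \cite{JW}, to a holomorphic vector bundle $\sE_D$.
It has an asymptotically translation-invariant \PHYM\ metric with $|F_H|\in L^2_{\rm loc}$ if and only if $\sE_D$ is $\mu$--polystable and $\sE$ is polystable.
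\end{cor}

If $\sE_D$ is $\mu$--stable, then no proper saturated subsheaf has the same $\mu_D$, so $\sE$ is stable.
This recovers \cite[Theorem 1.1]{JW}.

Conversely, the extension to $Z$ can be reconstructed from the metric.

\begin{theorem}\label{Thm_Converse}
Let $H$ be a \PHYM\ metric with standard determinant and $|F_H|\in L^2_{\rm loc}$ on a reflexive sheaf over $V$.
Suppose that, outside a compact set, the sheaf is locally free, $F_H$ is bounded and $\iota_{\del_\theta}F_H\in L^2$.
Then the sheaf has a unique parabolic extension to $Z$ to which $H$ is adapted, and this extension is polystable.
\end{theorem}

\begin{cor}\label{Cor_Surfaces}
If $n=2$, then Theorem~\ref{Thm_Main} gives a bijection between the isomorphism classes of
\begin{itemize}
\item polystable parabolic bundles over $(Z,D)$ with a standard metric on the determinant, and
\item projectively anti-self-dual unitary connections over $V$ with standard determinant and $F^\circ\in L^2(V)$.
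\end{itemize}
\end{cor}

\begin{remark}
Theorem~\ref{Thm_Main} has no additional hypothesis in any dimension.
For $n\geq3$, however, Theorem~\ref{Thm_Converse} is only a partial converse.
We do not know whether the boundedness of $F_H$ can be dropped.
\end{remark}

\paragraph{Examples and applications}

Polystability of $\sE_D$ is not sufficient for existence: for connected $D$, the bundle $\sO\oplus\sO(D)$ with trivial weights is not polystable.
Nor is it necessary.
If the weights are trivial, $\sE_D$ is $\mu$--semistable and $\sE$ is $\mu$--stable on one nearby fibre, then $\sE$ is stable.
Thus a family of stable bundles on a curve which degenerates to a non-polystable semistable bundle gives an instanton as in Theorem~\ref{Thm_Dichotomy}(2).

We allow $D$ to be disconnected, so Corollary~\ref{Cor_Surfaces} applies to $\R\times S^1\times C$ for every compact Riemann surface $C$.
For rank two and odd degree such a correspondence was conjectured by Donaldson and proved by Owens \cite{Owens}.
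For $C$ a torus, Yoshino \cite{Y} attached polystable parabolic bundles to finite energy instantons and left the opposite direction open.

\paragraph{Proof idea}

If $\sE_D$ is not polystable, then there is no translation-invariant solution to perturb.
We instead rescale the Bando--Siu metrics on the Jordan--H\"older quotients of $\sE_D$ by powers of $\ell$.
Such rescalings are familiar from the Yang--Mills flow on semistable bundles; see \cite{HKKP}.
The result solves the equation up to $O(\ell^{-2})$, but only at distance at least $\ell^{-2}$ from the singular set.
This error is too large for the theorems quoted above.
However, it is dominated by the barrier $\log\ell$, and the omitted region is so thin that an integration by parts barely detects it.
Exhausting by Dirichlet problems, as in \cite{Ni,M}, we obtain an exact solution outside a ball.
We then show that its analytic stability is the stability of $\sE$, so that Mochizuki's theorem removes the ball.
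As in \cite{S,Zh}, this requires extending subsheaves of finite degree across $D$.

\paragraph{Conventions}

The letters $c$ and $A$ stand for positive constants which may vary from line to line.
The relation $x\lesssim y$ means $x\le cy$, and $x\asymp y$ means $x\lesssim y\lesssim x$.
The Laplacian is $\Delta=\rd^*\rd$, so subharmonic means $\Delta u\le0$.
For metrics with equal determinant, $d(H,He^s):=|s|=(\tr s^2)^{1/2}$ is the pointwise distance in the symmetric space.
If $D$ is disconnected, then filtrations, weights, (semi)stability over $D$ and all constructions on the end refer to each component separately.

\section{ACyl K\"ahler manifolds}\label{Sec_ACyl}

\begin{definition}\label{Def_ACyl}
Let $Z$ be a compact connected complex manifold.
Let $D$ be a smooth divisor with a K\"ahler form $\omega_D$, cut out by a holomorphic function $w=e^{-\ell-i\theta}$ defined near $D$.
Let $p$ be a smooth retraction of a neighbourhood of $D$ onto $D$.
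A K\"ahler form $\omega$ on $V:=Z\setminus D$ is \textbf{ACyl} if, for some $\delta\in(0,1)$,
\[
 \omega=\rd\ell\wedge\rd\theta+p^*\omega_D+O(e^{-\delta\ell})
\]
with all derivatives, measured in the product metric on $\R\times S^1\times D$.
\end{definition}

Extend $\ell$ to a smooth function $V\to[2,\infty)$.
It is pluriharmonic for $\ell\ge L_0$, where $L_0\gg1$ is fixed.
Write $V_L:=\{\ell\le L\}$ and $W_L:=\{L\le\ell\le L+1\}$, and denote the fibres of $w$ by $D_w$.
Fix a smooth non-increasing function $\eta$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$.
For $T\ge L_0$ the function $\eta_T:=\eta(\ell/T)$ satisfies $|\del\delbar\eta_T|\lesssim T^{-2}$.

\subsection{Parabolic sheaves and stability}

\begin{definition}
A \textbf{parabolic reflexive sheaf} is a reflexive sheaf $\sE$ over $Z$ together with a filtration $0=\sG_0\subset\dots\subset\sG_m=\sE_D$ of the torsion-free sheaf $\sE_D:=\sE|_D$, with torsion-free quotients, and weights $1>\alpha_1>\dots>\alpha_m\ge0$.
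For $\alpha\in[0,1)$, the subsheaf $\sE^\alpha\subset\sE$ consists of the sections whose restriction to $D$ lies in $\sum_{\alpha_j\ge\alpha}\sG_j$.
Morphisms and direct sums are required to respect all $\sE^\alpha$.
\end{definition}

Set $r:=\rk\sE$ and $\wt(\sE):=\sum\alpha_j\rk(\sG_j/\sG_{j-1})$.
Let $S$ be the singular set of $\sE$ in $V$, and $E$ the vector bundle over $V\setminus S$ underlying $\sE$.
A saturated subsheaf $\sF\subset\sE$ satisfies $\sF|_D\subset\sE_D$ and inherits the filtration $\sF|_D\cap\sG_j$.

A Hermitian holomorphic line bundle over $V$ is \textbf{standard} if it extends to $Z$ in such a way that $|w|^{-2a}$ times the metric is a smooth metric across $D$, for some $a\in\R$.
For a standard metric $h_\sF$ on the determinant of a parabolic sheaf $\sF$ we require $a=\wt(\sF)$.
Its Chern form is smooth over $Z$, and therefore
\begin{equation}\label{Eq_Degree}
 \int_{V_T}c_1(h_\sF)\wedge\omega^{n-1}=2\pi(n-1)T\deg_D\sF+\deg_V\sF+o(1).
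\end{equation}
Here $\deg_D\sF:=\int_Dc_1(\sF)\wedge\omega_D^{n-2}$, and \eqref{Eq_Degree} defines $\deg_V\sF$.
By Stokes' theorem, $\deg_V\sF$ is a linear function of $c_1(\sF)\in H^2(Z,\R)$ plus $\int_D\wt(\sF)\,\omega_D^{n-1}$.
Dividing by the rank gives the slopes $\mu_D$ and $\mu_V$.

\begin{definition}
$\sE$ is \textbf{semistable at infinity} if all $\sG_j/\sG_{j-1}$ are $\mu$--semistable and have the same slope.
It is \textbf{stable} if, in addition, every saturated $\sF\subset\sE$ with $0<\rk\sF<r$ and $\mu_D(\sF)=\mu_D(\sE)$ satisfies $\mu_V(\sF)<\mu_V(\sE)$.
It is \textbf{polystable} if it is semistable at infinity and a direct sum of stable parabolic sheaves with the same $\mu_V$.
\end{definition}

The equation $K_H=0$ is conformally invariant.
We therefore fix a standard metric $h$ on $\det\sE$, and \emph{all metrics named $H$ or $H_j$ induce $h$} unless we say otherwise.

\begin{definition}
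A metric $H$ on $E$ is \textbf{adapted} if, for every $\epsilon>0$ and every section $\sigma$ of $\sE^\alpha$ over an open set $U\subset Z$, the function $e^{(\alpha-\epsilon)\ell}|\sigma|_H$ is bounded near each point of $U$.
\end{definition}

\subsection{Linear analysis}

\begin{prop}\label{Prop_Linear}
\leavevmode
\begin{enumerate}
\item If $u\ge0$ and $\Delta u\le c_0$ on a ball $B$ of fixed small radius centred at $x$, then $u(x)\lesssim c_0+\int_Bu$.
\item If $u$ is subharmonic for $\ell>L-1\geq L_0$ and $\int_{W_T}u^+=o(T)$, then $u\le\max_{\del V_L}u$ for $\ell\ge L$. If $u$ is subharmonic on all of $V$, then it is constant.
\item Let $Y\subset V$ be analytic of codimension at least two. Let $f$ be continuous off $Y$ with $\Delta f\le c$ there, and locally $|f|\lesssim1+|\log\dist(\cdot,Y)|$. Then the distribution $\Delta f$ on $V$ is a measure without mass on $Y$.
\item If $g=O(e^{-\delta\ell})$ is smooth and $\int_Vg=0$, then $\Delta f=g$ has a bounded solution.
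\end{enumerate}
\end{prop}

\begin{proof}
(1) is the mean value inequality.
In (2) it gives $u^+=o(\ell)$, and we apply the maximum principle to $u-\epsilon\ell$.

For (3), take cut-offs $\chi_t$ vanishing within distance $t$ of $Y$, with $|\nabla^k\chi_t|\lesssim t^{-k}$.
The $2t$--neighbourhood of $Y$ locally has volume $O(t^4)$.
So $\int f\Delta(\chi_t\varphi)\to\int f\Delta\varphi$ for test functions $\varphi$, and monotone convergence applies.

In (4), $|\int g\varphi|\lesssim\|\rd\varphi\|_{L^2}$, so the Riesz theorem gives a solution with $\rd f\in L^2$.
Then $\int_{W_T}|f|\lesssim T^{1/2}$, and (2) applies to $|f|+ce^{-\delta\ell}$.
\end{proof}

\subsection{A background metric}\label{Sec_Background}

Refine $\sG_\bullet$ by the Harder--Narasimhan--Seshadri filtrations of its quotients.
This gives $\mu$--stable torsion-free quotients $\sQ_1,\dots,\sQ_q$ with weights $a_1\ge\dots\ge a_q$, whose slopes are non-increasing among those of equal weight.
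Let $\Sigma\subset Z$ be the union of the singular sets of $\sE$ and of the $\sQ_i$.
It has codimension at least three in $Z$, and $\Sigma\cap V=S$.

Let $\varrho\le\frac12$ be a regularised distance to $\Sigma$ with respect to a Hermitian metric $\omega_Z$ on $Z$, so that $|\nabla^k\varrho|\lesssim\varrho^{1-k}$.
If $\Sigma=\emptyset$, then $\varrho:=\frac12$.
The set $\{\varrho\le t\}$ has $\omega_Z$--volume $O(t^6)$.
Thickening by a disc of radius $t$ shows that it meets each $D_w$ in volume $O(t^4)$.
In particular, $\int_{W_L}|\log\varrho|\lesssim1$.
Set
\[
 G:=\{\ell\ge L_0,\ \varrho\ge\ell^{-2}\}\qquad\text{and}\qquad\chi:=1-\eta(\ell^2\varrho/2).
\]
Then $\chi$ vanishes where $\varrho\le2\ell^{-2}$, and
\begin{equation}\label{Eq_Chi}
 \int_{D_w}(1-\chi)+|\nabla\chi|+|\nabla^2\chi|\lesssim\ell^{-4}.
\end{equation}

Cover $Z$ by finitely many small charts $U$ with $U\cap D$ connected, and let $\rho_U$ be a partition of unity.
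Near $\bar U$, trivialise $\det\sE$ and, for each $i$, choose generators of the preimage in $\sE$ of the $i$--th step of the refined filtration.
Give these generators the weight $a_i$.
List all of them as $\sigma_j$, with weights $\beta_j$.
For an index set $J$ write $\sigma_J:=\bigwedge_{j\in J}\sigma_j$ and $\beta_J:=\sum_{j\in J}\beta_j$.

Define metrics $Q_U$ and $Q$ on $E$ through their duals,
\[
 Q_U^*:=\sum_je^{2\beta_j\ell}|\langle\cdot,\sigma_j\rangle|^2\qquad\text{and}\qquad Q^*:=\sum_U\rho_UQ_U^*.
\]
Generators over overlapping charts are bounded combinations of each other, so $Q\asymp Q_U$ over $U$.

Near a point of $D\setminus\Sigma$, let $e_1,\dots,e_r$ be a holomorphic frame compatible with $\sG_\bullet$ along $D$, with weights $b_1,\dots,b_r$.
The $k$--th coefficient of a section of $\sE^\alpha$ is $O(|w|^{\alpha-b_k})$.
Hence in such a frame
\begin{equation}\label{Eq_Diag}
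 Q\asymp\diag(e^{-2b_k\ell}).
\end{equation}
It also follows that for $|J|=r$ the holomorphic function $\sigma_J$ vanishes along $D$ to order at least $\beta_J-\wt(\sE)$.

Now consider the $J$ containing exactly $\rk\sQ_i$ generators from the $i$--th family, for each $i$.
They have $\beta_J=\wt(\sE)$, and the common zeros of these $\sigma_J$ lie in $\Sigma$.
By the \L ojasiewicz inequality, at every $x\notin\Sigma$ one of them satisfies $|\sigma_J|\gtrsim\varrho^A$.
It defines a frame on the $\omega_Z$--ball of radius $c\varrho(x)^A$ around $x$, which we call a \textbf{good frame}.

By the Cauchy--Binet formula, $\psi:=\log(h/\det Q)$ satisfies $e^\psi\asymp\sum_Je^{2(\beta_J-\wt\sE)\ell}|\sigma_J|^2$.
The last two paragraphs therefore give
\begin{equation}\label{Eq_Psi}
 -c|\log\varrho|\le\psi\le c.
\end{equation}
Set $H_0:=e^{\psi/r}Q$, which induces $h$.
For any $H$ set
\[
 \nu_H:=\log\tr(Q^{-1}H)\qquad\text{and}\qquad\nu_{H,U}:=\log\sum_je^{2\beta_j\ell}|\sigma_j|_H^2.
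\]

\begin{prop}\label{Prop_Nu}
With constants independent of $H$, we have $|\nu_H-\nu_{H,U}|\le c$ and
\begin{equation}\label{Eq_NuD}
 \nu_H-c\le d(H,H_0)\le r\nu_H+c|\log\varrho|.
\end{equation}
Wherever $K_H=0$, we have $\Delta\nu_{H,U}\le c$.
The metric $H$ is adapted if and only if $\nu_H\le\epsilon\ell+c_\epsilon$ for all $\epsilon>0$.
In that case $\int_{W_L}d(H,H_0)=o(L)$.
\end{prop}

\begin{proof}
The largest eigenvalue of the trace-free endomorphism $s=\log H_0^{-1}H$ lies between $|s|/r$ and $|s|$, and between $\nu_H-\psi/r-\log r$ and $\nu_H-\psi/r$.
With \eqref{Eq_Psi} this gives \eqref{Eq_NuD}.
If $K_H=0$, then $\Lambda F_H$ is bounded, so $\Delta\log|\sigma_j|_H^2\le c$.
Such a bound passes to the logarithm of a sum.
The other assertions follow from the definitions.
\end{proof}

\begin{prop}\label{Prop_Morphism}
A holomorphic map $E\to E'$ which is bounded with respect to adapted metrics extends to a morphism of parabolic sheaves.
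\end{prop}

\begin{proof}
Work near a point of $D\setminus(\Sigma\cup\Sigma')$.
By \eqref{Eq_Diag} and \eqref{Eq_NuD}, the matrix entry from $e_k$ to $e_j'$ is $O(|w|^{b_k-b'_j-\epsilon})$ for every $\epsilon>0$.
So it is holomorphic across $D$, and vanishes on $D$ if $b_j'<b_k$.
The map extends over $\Sigma\cup\Sigma'$ because $\sE'$ is reflexive.
It preserves the filtrations because their steps are saturated.
\end{proof}

\section{The model at infinity}\label{Sec_Model}

Let $\lambda_i$ and $\lambda$ be the Einstein constants corresponding to the slopes of $\sQ_i$ and $\sE_D$.
By \cite[Theorems 2 and 3]{BS}, over $D\setminus\Sigma$ the sheaf $\sQ_i$ has a metric $h_i$ with $i\Lambda F_{h_i}=\lambda_i$, for which local sections of $\sQ_i$ and of $\sQ_i^*$ are bounded near $\Sigma$.
Let $F_\infty$ be the pullback by $p$ of the curvature of $\bigoplus h_i$.
Set
\[
 \kappa:=\bigoplus(\lambda_i-\lambda)\,\mathrm{id}_{\sQ_i}.
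\]
Then $\sE$ is semistable at infinity if and only if $\kappa=0$.

\begin{prop}\label{Prop_Model}
For $L_0\gg1$ there are a metric $H_1$ on $E|_G$ and a smooth $H_1$--orthogonal splitting $E|_G\cong\bigoplus p^*\sQ_i$ such that
\[
 d(H_1,H_0)\lesssim\log\ell
\]
and, for $0\le\epsilon\ll1$, the metric $H_{1,\epsilon}:=H_1e^{-\epsilon\ell\kappa}$ satisfies
\[
 F^\circ_{H_{1,\epsilon}}=F_\infty^\circ+O(\ell^{-2})\qquad\text{and}\qquad K_{H_{1,\epsilon}}=\kappa+O(\ell^{-2}).
\]
The last identity also holds for the restriction to $G\cap D_w$, with $K$ computed on $D_w$.
\end{prop}

\begin{proof}\steps
Call a tensor \emph{moderate} if, in good frames and holomorphic coordinates on $Z$, each of its derivatives is bounded by a power of $1/\varrho$.

\begin{step}
The metrics $h_i$ and their inverses are moderate.
\end{step}

In a good frame $h_i$ is bounded, since the frame is taken from a finite list of sections.
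Local generators of $\sQ_i^*$ are bounded too.
By the \L ojasiewicz inequality, their pairing with the frame has a maximal minor of size at least $c\varrho^A$.
So $\det h_i\gtrsim\varrho^A$ and $h_i^{-1}=O(\varrho^{-A})$.
Proposition~\ref{Prop_Interior} bounds the derivatives.

\begin{step}
We identify $E|_G$ with $\bigoplus p^*\sQ_i$.
\end{step}

Let $Q'$ be defined like $Q$, but with all weights replaced by zero.
It is moderate, and so is its inverse.
Over $D\setminus\Sigma$ it splits the refined filtration.
In this splitting $\delbar_{\sE_D}=\nabla_D^{0,1}+\gamma$, where $\nabla_D$ is the Chern connection of $\bigoplus h_i$.
The form $\gamma$ is moderate and maps $\sQ_j$ to $\bigoplus_{i<j}\sQ_i$.

Define $\Phi\colon p^*\sE_D\to E$ by
\[
 \Phi_x(v):=\sum_U\rho_U(p(x))\sum_j\langle v,\sigma_j(p(x))\rangle_{Q'}\,\sigma_j(x).
\]
This map is moderate and equals the identity over $D\setminus\Sigma$.
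On $G$ the quantity $|w|=e^{-\ell}$ is eventually smaller than any power of $\varrho$, so $\Phi$ is invertible there.
We have
\[
 \Phi^{-1}\delbar_E\Phi=\bigl(p^*(\nabla_D+\gamma)\bigr)^{0,1}+\mathfrak e,
\]
where $\mathfrak e$ is a moderate $1$--form whose pullback to $D$ vanishes.
In the metric $\omega$, both $\mathfrak e$ and its first derivative are therefore $O(e^{-\ell}\varrho^{-A})$.

\begin{step}
We define the metric and estimate its curvature.
\end{step}

For an integer $N$ set
\[
 t_i:=\bigl(a_i+\tfrac\epsilon2(\lambda_i-\lambda)\bigr)\ell-Ni\log\ell.
\]
Let $H_{1,\epsilon}$ be the conformal multiple of $\Phi_*\bigoplus e^{-2t_i}h_i$ which induces $h$.
The conformal factor is independent of $\epsilon$ and does not affect $F^\circ$.
For small $\epsilon$ the coefficients of $\ell$ in $t_i$ are non-increasing in $i$ and lie in an interval of length less than one.

Conjugation by $\bigoplus e^{-t_i}$ brings us back to the metric $\bigoplus h_i$, and multiplies the block from $\sQ_j$ to $\sQ_i$ by $e^{t_j-t_i}$.
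Thus $\gamma$ becomes $O(\ell^{-N}\varrho^{-A})$, while $\mathfrak e$ remains exponentially small on $G$.
The same holds for their first derivatives, and $A$ does not depend on $N$.
The curvature is therefore
\[
 F_\infty+2\bigoplus\del\delbar t_i+O(\ell^{2A-N}).
\]
Since $\del\delbar\ell=0$, we have $\del\delbar t_i=O(\ell^{-2})$.
Choose $N\ge2A+2$.
The assertions about $K$ follow because $F_\infty$ grows at most polynomially on $G$, whereas $\omega$ converges exponentially.

\begin{step}
We have $d(H_1,H_0)\lesssim\log\ell$.
\end{step}

The conformal factor lies between $\ell^{-c}$ and $\ell^c$.
A generator satisfies $\Phi^{-1}\sigma_j=p^*(\sigma_j|_D)+O(e^{-\ell}\varrho^{-A})$, so $|\sigma_j|_{H_1}\lesssim\ell^ce^{-\beta_j\ell}$.
Hence $\nu_{H_1}\lesssim\log\ell$, and \eqref{Eq_NuD} applies.
\end{proof}

\begin{prop}\label{Prop_Semistable}
If $\sE$ has an adapted \PHYM\ metric, then it is semistable at infinity.
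\end{prop}

\begin{proof}
Let $H$ be such a metric and suppose that $\kappa\ne0$.
Fix a small $\epsilon>0$ and set $s:=\log H_{1,\epsilon}^{-1}H$ on $G$.
We have $\log H_{1,\epsilon}^{-1}H_1=\epsilon\ell\kappa$ and $d(H,H_1)=o(\ell)$.
In non-positive curvature the inverse of the exponential map does not increase distances.
So $s=\epsilon\ell\kappa+o(\ell)$, and \eqref{Eq_DeltaD} gives
\[
 \Delta|s|\le-2|\kappa|+o(1).
\]
Test this against $\varphi:=\chi\cdot(\eta_{2T}-\eta_T)$.
The right-hand side contributes at most $-cT$.
By \eqref{Eq_Chi} and $|s|\lesssim\ell$, however, $\int|s||\Delta\varphi|$ is bounded as $T\to\infty$.
This is a contradiction.
\end{proof}

\section{A priori estimate}\label{Sec_APriori}

\begin{prop}\label{Prop_Exterior}
If $\sE$ is semistable at infinity, then $E$ has a metric $H_2$ such that $K_{H_2}$ has compact support in $V\setminus S$ and $\nu_{H_2}\le c\log\ell$.
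\end{prop}

\begin{proof}\steps
Fix a small closed ball $B\subset V\setminus S$.
Exhaust $V\setminus(S\cup B)$ by compact domains $\Omega_j$ with smooth boundary.
Donaldson \cite{D92} solved the Dirichlet problem for $\Lambda F=0$ on compact K\"ahler manifolds with non-empty boundary, for arbitrary boundary values.
After a conformal change this gives \PHYM\ metrics $H^j$ over $\Omega_j$ which induce $h$ and agree with $H_0$ on $\del\Omega_j$.
Extend them by $H_0$, and set
\[
 u_j:=\max\{\nu_{H^j},0\}\qquad\text{and}\qquad M_j:=\sup\frac{u_j}{\log\ell}<\infty.
\]

It suffices to bound $M_j$.
Indeed, by \eqref{Eq_NuD} and Proposition~\ref{Prop_Interior}, a subsequence of $H^j$ then converges smoothly on compact subsets of $V\setminus(S\cup B)$.
We obtain $H_2$ by interpolating between the limit and $H_0$ near $B$.
Suppose therefore that $M_j\to\infty$.

\begin{step}\label{Step_MeanValue}
On each chart, $u_j$ is within a uniformly bounded distance of a non-negative function whose Laplacian is at most $c$.
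\end{step}

Choose a constant $c_0>\max\{\sup\nu_{H_0,U},0\}$ and consider $\max\{\nu_{H^j,U},c_0\}$.
This function equals $c_0$ near $\del\Omega_j$ and outside $\Omega_j$, in particular near $S$.
The claim follows from Proposition~\ref{Prop_Nu}.
Consequently, Proposition~\ref{Prop_Linear}(1) holds for $u_j$, uniformly in $j$.

\begin{step}\label{Step_Compact}
Along a subsequence, $u_j/M_j\to0$ uniformly on each $V_L$.
\end{step}

By Step~\ref{Step_MeanValue} and the compactness of bounded families of subharmonic functions, a subsequence converges in $L^1_{\rm loc}(V)$.
The limit is subharmonic, lies between $0$ and $\log\ell$, and vanishes on $B$.
By Proposition~\ref{Prop_Linear}(2) it is zero.
The mean value inequality makes the convergence locally uniform.

\begin{step}
For $c_1\gg1$ the function $v_j:=\max\{d(H^j,H_1)-c_1\log\ell,0\}$ is subharmonic in the interior of $G$. It vanishes for large $\ell$, and $v_j\lesssim M_j\log\ell$.
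\end{step}

Since $\kappa=0$, \eqref{Eq_DeltaD} gives $\Delta d(H^j,H_1)\le c\ell^{-2}$ on $G\cap\Omega_j$.
On the other hand, $\Delta\log\ell=\ell^{-2}|\rd\ell|^2$.
We can also arrange that $d(H_0,H_1)<c_1\log\ell$.
Then $v_j$ vanishes near $\del\Omega_j$ and outside $\Omega_j$, and $v_j\le d(H^j,H_0)$.
The upper bound follows from \eqref{Eq_NuD}.

\begin{step}\label{Step_End}
We have $u_j\lesssim\log\ell+M_j$.
\end{step}

Fix a smooth $b\ge0$ supported in $(0,4)$, positive on $[1,3]$, with $\int b=1$.
For $L\ge L_0$ let $g(\ell)$ vanish for $\ell\le L_0$ and satisfy $g''=b(\ell-L_0)-b(\ell-L)$.
Then $0\le g'\le1$ and $0\le g\le\ell$.
Since $\ell$ is harmonic,
\[
 0\ge\int v_j\Delta(\chi g)=\int v_j\chi\bigl(b(\ell-L)-b(\ell-L_0)\bigr)|\rd\ell|^2+\int v_j\bigl(g\Delta\chi-2\langle\rd g,\rd\chi\rangle\bigr).
\]
By \eqref{Eq_Chi}, the last integral is bounded by $cM_j\int_{L_0}^\infty\ell^{-3}\log\ell\,\rd\ell$.
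The term with $b(\ell-L_0)$ is $O(M_j)$ as well.
Hence
\[
 \int_{L+1\le\ell\le L+3}\chi v_j\lesssim M_j
\]
uniformly in $L$.

On $G$ we have $u_j\le v_j+c\log\ell$ by \eqref{Eq_NuD}.
Over the same region, the integral of $(1-\chi)u_j$ is $O(L^{-4}M_j\log L)$.
The mean value inequality now proves the claim for $\ell\ge L_0+2$.
For smaller $\ell$ it is trivial.

\medskip
By Step~\ref{Step_End} there is an $L_1$, independent of $j$, such that $u_j/\log\ell\le c+M_j/2$ for $\ell\ge L_1$.
On $V_{L_1}$ this ratio is $o(M_j)$ by Step~\ref{Step_Compact}.
This contradicts the definition of $M_j$.
\end{proof}

\section{Analytic and algebraic degrees}\label{Sec_Degree}

Throughout this section $H$ is adapted and $K_H$ has compact support in $V\setminus S$.
Let $\sF$ be a saturated coherent subsheaf of $\sE|_{V\setminus S}$ of rank $k$, with $H$--orthogonal projection $\pi$.
Set
\[
 \deg^\circ(\sF,H):=\int_V\tr(\pi K_H)-|\delbar\pi|^2\in[-\infty,\infty).
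\]

Saturated subsheaves of $\sE$ extend across analytic sets of codimension at least two.
To see this, embed $\sE$ locally into $\sO^M$ and apply Levi's extension theorem to the resulting meromorphic map to a Grassmannian.
So $\sF$ is defined over $V$.
It is a subbundle outside an analytic set $Y\supset S$ of codimension at least two.

Let $\tau$ denote a local generator of $\det\sF$.
Using $\Lambda^kE\cong\det E\otimes\Lambda^{r-k}E^*$, we find
\begin{equation}\label{Eq_Tau}
 |\tau|_Q^2\asymp e^{-\psi}\sum_{|J|=r-k}e^{2(\beta_J-\wt\sE)\ell}|\tau\wedge\sigma_J|^2.
\end{equation}
Here the $\tau\wedge\sigma_J$ are holomorphic functions with common zeros in $Y$.
With \eqref{Eq_NuD}, this shows that $\log|\tau|_H$ grows at most logarithmically near $Y$.
By Proposition~\ref{Prop_Linear}(3), the Chern--Weil formula
\begin{equation}\label{Eq_ChernWeil}
 \tfrac12\Delta\log|\tau|_H^2=\tr(\pi K_H)-|\delbar\pi|^2+\tfrac kr\,i\Lambda F_h
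\end{equation}
holds in the sense of distributions on $V$.
Set $c_\eta:=2\pi(n-1)\int_0^\infty\eta$.

\begin{prop}\label{Prop_DegreeFormula}
Let $\sF$ be a saturated subsheaf of $\sE$ over $Z$, and set $\phi:=\log(|\tau|^2_H/|\tau|^2_{h_\sF})$.
Then $\int_{W_L}|\phi|=o(L)$.
If $\mu_D(\sF)=\mu_D(\sE)$, then
\[
 \deg^\circ(\sF,H)=\frac{2\pi k}{(n-1)!}\bigl(\mu_V(\sF)-\mu_V(\sE)\bigr).
\]
\end{prop}

\begin{proof}
Divide each non-zero $\tau\wedge\sigma_J$ by the largest possible power of $w$.
Then \eqref{Eq_Tau} takes the form
\[
 \log\frac{|\tau|_Q^2}{|\tau|^2_{h_\sF}}=-\psi+\log\sum_Je^{2\gamma_J\ell}|g_J|^2+O(1),
\]
with $\gamma_J\in\R$ and holomorphic functions $g_J$ not vanishing identically on $D$.
Near a general point of $D$, the subsheaf $\sF$ is spanned by part of a compatible frame.
There the left-hand side is bounded, by \eqref{Eq_Diag}.
So $\max\gamma_J=0$.
The integrals of $|\log|g_J||$ over compact pieces of $D_w$ are bounded as $w\to0$.
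Together with \eqref{Eq_Psi} and Proposition~\ref{Prop_Nu}, this proves the first assertion.

It follows that $\int\phi\,\Delta\eta_T\to0$.
Integrating \eqref{Eq_ChernWeil} against $\eta_T$ and using \eqref{Eq_Degree} gives
\[
 \int\eta_T\bigl(\tr(\pi K_H)-|\delbar\pi|^2\bigr)
 =\frac{2\pi k}{(n-1)!}\Bigl(c_\eta T\bigl(\mu_D(\sF)-\mu_D(\sE)\bigr)+\mu_V(\sF)-\mu_V(\sE)\Bigr)+o(1).
\]
Let $T\to\infty$.
\end{proof}

\begin{prop}\label{Prop_Extension}
Suppose that $\sE$ is semistable at infinity and $\deg^\circ(\sF,H)>-\infty$.
Then $\sF$ extends to a saturated subsheaf of $\sE$ over $Z$ with $\mu_D(\sF)=\mu_D(\sE)$.
\end{prop}

\begin{proof}\steps
Define
\[
 |\tau|_P^2:=\sum_U\rho_U^2\sum_{|J|=r-k}|\tau\wedge\sigma_J|^2\qquad\text{and}\qquad\Theta:=i\del\delbar\log|\tau|_P^2.
\]
The inner sums have plurisubharmonic logarithms and are comparable on overlaps.
Moreover, $\rho_U^2\,\del\delbar\log\rho_U^2$ is bounded.
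By the convexity of $\log\sum e^{x_U}$, we have $\Theta\ge-c\,\omega_Z$.
By \eqref{Eq_Tau},
\begin{equation}\label{Eq_PQ}
 \bigl|\log(|\tau|_P/|\tau|_Q)\bigr|\lesssim\ell+|\log\varrho|.
\end{equation}
The current $\Theta$ represents $-2\pi c_1(\det\sF)$.
The number $m:=\int_{D_w}c_1(\det\sF)\wedge\omega^{n-2}$ does not depend on $w\neq0$.

\begin{step}
We have $m\le k\mu_D(\sE)$.
\end{step}

On $G$ we have $|\log(|\tau|_P/|\tau|_{H_1})|\lesssim\ell$.
Using $\Theta\ge-c\,\omega_Z$, \eqref{Eq_Chi} and an integration by parts on $D_w$, we obtain
\[
 -2\pi m=\int_{D_w}\Theta\wedge\omega^{n-2}\ge\int_{D_w}\chi\,i\del\delbar\log|\tau|_{H_1}^2\wedge\omega^{n-2}-O(\ell^{-3}).
\]
By Proposition~\ref{Prop_Model}, the restriction of $H_1$ to $G\cap D_w$ has $K=O(\ell^{-2})$.
Curvature decreases in subbundles, so the right-hand side is at least
\[
 -\frac kr\int_{D_w}\chi\,iF_h\wedge\omega^{n-2}-o(1)=-2\pi k\mu_D(\sE)-o(1).
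\]
Let $w\to0$.

\begin{step}
We have $m=k\mu_D(\sE)$, and $\Theta+c\,\omega_Z$ has finite mass near $D$.
\end{step}

For $\ell\ge L_1\gg1$ the form
\[
 \omega':=\omega-(1-e^{-\delta\ell/2})\,\rd\ell\wedge\rd\theta
\]
satisfies $\omega'\gtrsim\omega_Z$ and has finite volume.
Moreover,
\[
 (\omega')^{n-1}=\omega^{n-1}-(n-1)(1-e^{-\delta\ell/2})\,\rd\ell\wedge\rd\theta\wedge\omega^{n-2}.
\]
By \eqref{Eq_PQ} and Proposition~\ref{Prop_Nu}, the integral of $\log(|\tau|_P/|\tau|_H)$ against $\Delta\eta_T$ is bounded.
So \eqref{Eq_ChernWeil}, \eqref{Eq_Degree} and the finiteness of $\deg^\circ(\sF,H)$ give
\[
 \int\eta_T\Theta\wedge\omega^{n-1}=-2\pi c_\eta Tk\mu_D(\sE)+O(1).
\]
Integrating the remaining term over the fibres $D_w$, we arrive at
\[
 \int\eta_T(1-\eta_{L_1})\,\Theta\wedge(\omega')^{n-1}=2\pi c_\eta T\bigl(m-k\mu_D(\sE)\bigr)+O(1).
\]
The left-hand side is bounded below, and $m\le k\mu_D(\sE)$.
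Hence equality holds and the left-hand side is bounded.

\begin{step}
The subsheaf $\sF$ extends.
\end{step}

Near a point of $D\setminus\Sigma$, the formula for $P$ defines a smooth metric on $\Lambda^k\sE$.
Up to a bounded error, the $\omega_Z$--trace of $\Theta$ is the squared norm of the second fundamental form of $\det\sF\subset\Lambda^k\sE$.
So the projection $\pi'$ onto $\sF$, taken with respect to a smooth metric, has square-integrable derivative.
It is bounded and $D\cup Y$ has capacity zero.
Therefore $\pi'\in W^{1,2}$ across $D$, and $(1-\pi')\delbar\pi'=0$.

By the regularity theorem of Uhlenbeck and Yau \cite[Section 7]{UY}, which is local, such a projection defines a coherent subsheaf.
Thus $\sF$ extends to $Z\setminus\Sigma$, and then to $Z$ by Levi's theorem.
Finally, $\deg_D\sF=m$.
\end{proof}

\section{Existence and uniqueness of \texorpdfstring{\PHYM}{PHYM} metrics}

We use the following result.

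\begin{theorem}[{Mochizuki \cite[Theorem 2.5]{M}}]\label{Thm_Mochizuki}
Let $X$ be a connected K\"ahler manifold on which bounded subharmonic functions are harmonic.
Let $\varphi>0$ be an integrable function such that every bounded $f\ge0$ with $\Delta f\le b\varphi$ satisfies $\sup f\le c_b(1+\int f\varphi)$.
Let $H$ be a metric on a holomorphic vector bundle over $X$ with $|\Lambda F_H|\lesssim\varphi$.
If $\deg^\circ(\sF,H)<0$ for all non-zero proper saturated subsheaves $\sF$, then there is a \PHYM\ metric with the same determinant as $H$ and at bounded distance from $H$.
\end{theorem}

The hypotheses on $X$ hold for $X=V\setminus S$ and $\varphi=e^{-\ell}$.
Indeed, for bounded $f$ the inequality $\Delta f\le b\varphi$ extends across $S$, and $f+cbe^{-\ell}$ is subharmonic on the end.
Now apply Proposition~\ref{Prop_Linear}(1) and (2).

\begin{proof}[Proof of Theorem~\ref{Thm_Main}, except for (3)]\steps
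\leavevmode
\begin{step}
A stable $\sE$ has a \PHYM\ metric with $\nu_H\le c\log\ell$.
\end{step}

Take $H_2$ from Proposition~\ref{Prop_Exterior}.
By Propositions~\ref{Prop_Extension} and~\ref{Prop_DegreeFormula}, $\deg^\circ(\sF,H_2)<0$ for all non-zero proper saturated subsheaves over $V\setminus S$.
The Poisson equation is always solvable on a connected non-compact manifold.
So a conformal multiple of $H_2$ has $i\Lambda F=K_{H_2}$, which has compact support.
Apply Theorem~\ref{Thm_Mochizuki} and undo the conformal change.

\begin{step}\label{Step_Polystable}
The same holds for a polystable $\sE$.
\end{step}

Apply the first step to each stable summand $\sF$, say of rank $k$.
The function $\frac1ri\Lambda F_h-\frac1ki\Lambda F_{h_\sF}$ converges exponentially to a function of mean zero on each component of $D$.
Its integral over $V_T$ tends to zero by \eqref{Eq_Degree}.
Solving first on $D$ and then using Proposition~\ref{Prop_Linear}(4), we write it as the Laplacian of a bounded function.
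So after bounded conformal changes all summands have $i\Lambda F=\frac1ri\Lambda F_h$.
Their direct sum is \PHYM, and another bounded conformal change makes its determinant $h$.

\begin{step}
If $\sE$ has an adapted \PHYM\ metric $H$, then it is polystable.
\end{step}

By Proposition~\ref{Prop_Semistable}, $\sE$ is semistable at infinity.
If it is not stable, then some non-zero proper saturated $\sF$ has $\mu_D(\sF)=\mu_D(\sE)$ and $\mu_V(\sF)\ge\mu_V(\sE)$.
Proposition~\ref{Prop_DegreeFormula} forces equality and $\delbar\pi=0$.
By Proposition~\ref{Prop_Morphism}, $\pi$ splits $\sE$ into two parabolic summands, and these have the same slopes.

On each summand $H$ is \PHYM.
The function $\phi$ of Proposition~\ref{Prop_DegreeFormula} has bounded Laplacian by \eqref{Eq_ChernWeil}.
It is therefore smooth, and $\phi=o(\ell)$ by the mean value inequality.
So the restricted metric is adapted once its determinant is normalised.
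Conclude by induction on the rank.

\begin{step}
Assertions (1) and (2) hold.
\end{step}

Let $H$ and $He^s$ be adapted and \PHYM.
By \eqref{Eq_DeltaD}, \eqref{Eq_NuD} and Proposition~\ref{Prop_Linear}(3), $|s|$ is subharmonic on $V$.
Since $\int_{W_L}|s|=o(L)$, it is constant.
Now \eqref{Eq_DeltaS} shows that $s$ is parallel.
By Proposition~\ref{Prop_Morphism}, $e^{s/2}$ is an automorphism of $\sE$, and it relates the two metrics.
The spectral projections of $s$ split $\sE$, so $s=0$ if $\sE$ is stable.
Finally, (2) holds for the metric from Step~\ref{Step_Polystable}, and hence for every adapted \PHYM\ metric.
\end{proof}

\section{Curvature and decay estimates}

\begin{proof}[Proof of Theorem~\ref{Thm_Main}(3)]
We first work locally near a point of $S$.
The generators $\sigma_j$ give a surjection $\sO^M\to\sE$.
Let $P$ be the quotient metric, rescaled to induce $h$.
Then $F_P^\circ$ is the pullback of a smooth form by a meromorphic map to a Grassmannian.
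The graph of this map has locally finite volume, so $\tr(F_P^\circ\wedge F_P^\circ)\wedge\omega^{n-2}$ is locally integrable.

Moreover, $|F_P^\circ|\lesssim-\Delta\log\sum_{|J|=r}|\sigma_J|^2$.
Since $\{\varrho\le t\}$ has volume $O(t^6)$, integration against a cut-off gives $\int_{\varrho\le t}|F_P^\circ|\lesssim t^4|\log t|$.
The endomorphism $s:=\log P^{-1}H$ is $O(|\log\varrho|)$.
Testing \eqref{Eq_DeltaS} against a cut-off yields
\[
 \int_{t\le\varrho\le2t}|s||F_P^\circ|+\Gamma\lesssim t^4|\log t|^2.
\]
So $\varrho^{-2}(|s||F_P^\circ|+\Gamma)$ is locally integrable.
Now apply \eqref{Eq_Energy} with cut-offs $\zeta$ which vanish near $S$ and satisfy $|\del\delbar\zeta|\lesssim\varrho^{-2}$.
This proves $|F_H|\in L^2_{\rm loc}$.

If $n=2$, then $\Sigma=\emptyset$ and $F_\infty^\circ=0$.
Let $P$ be a smooth extension of $H_1$ to $V$.
Then $|F_P^\circ|\lesssim\ell^{-2}$ and $|s|\lesssim\log\ell$.
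By \eqref{Eq_DeltaS}, $\int_{T\le\ell\le2T}\Gamma\lesssim T^{-1}\log^2T$.
Hence \eqref{Eq_Energy} with $\zeta=\eta_T$ bounds $\int\eta_T|F_H^\circ|^2$ independently of $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Dichotomy}]\steps
Theorem~\ref{Thm_Main}(2) gives $N(L)\lesssim\log L$.
By Proposition~\ref{Prop_Interior}, all derivatives of $H$ grow at most polynomially.
Identify $E$ with $p^*\sE_D$ smoothly near $D$, and let $H_D:=\bar H|_D$.
After a conformal change by $1+O(e^{-\ell})$, we may regard $H$ as a metric over the \emph{product} cylinder with determinant $\det H_D$.
There it satisfies $K_H=O(e^{-\delta\ell/2})$.
Write $H=H_De^s$.

\begin{step}
We prove (1).
\end{step}

Choose $\bar H$ so that $H_D$ is \PHYM.
On $V$ we then have $K_{\bar H}=O(e^{-\delta\ell})$, so $d(H,\bar H)+ce^{-\delta\ell}$ is subharmonic on the end.
By Proposition~\ref{Prop_Linear}(2), $s$ is bounded.
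By Proposition~\ref{Prop_Interior}, so are all its derivatives.

To prove decay we adapt the averaging argument of \cite{BS,JW}.
Let $\bar s_L$ be the $L^2(W_L)$--projection of $s$ onto the parallel endomorphisms.
The metric $H_De^{\bar s_L}$ is \PHYM\ and has the same connection as $H_D$.
Write $H=H_De^{\bar s_L}e^{s_L}$.
All these endomorphisms are uniformly bounded, so $|s_L|\asymp|s-\bar s_L|$ and $|\nabla s_L|\asymp|\nabla s|$.
By \eqref{Eq_DeltaS},
\[
 \Delta|s_L|^2+c^{-1}|\nabla s|^2\lesssim e^{-\delta\ell/2}.
\]
Test this against $\eta_T$ times a cut-off which rises from $0$ to $1$ across $W_L$, and let $T\to\infty$.
By the Poincar\'e inequality on $W_L$, the energy $e(L):=\int_{\ell\ge L}|\nabla s|^2$ is finite and satisfies
\[
 e(L+1)\lesssim\int_{W_L}|s-\bar s_L|^2+e^{-\delta L/2}\lesssim e(L)-e(L+1)+e^{-\delta L/2}.
\]
So $e(L)$ decays exponentially.
Consequently, $\bar s_L$ converges to a parallel $\bar s$, and $\|s-\bar s\|_{L^2(W_L)}$ decays exponentially.
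Interpolation with the derivative bounds proves (1).

\begin{step}
We prove (2).
\end{step}

As $\sE_D$ is semistable but not polystable, it has a saturated subsheaf $\sG$ of the same slope which is not a direct summand.
Consider the $L^2$ endomorphisms which have image in $\sG$ and restrict to the identity on $\sG$.
They form a closed affine space disjoint from the finite-dimensional space $H^0(D,\mathscr End\,\sE_D)$.
The two spaces therefore have positive distance.
By the Poincar\'e inequality for $\delbar$, every $W^{1,2}$ projection $\pi$ onto $\sG$ satisfies $\int_D|\delbar\pi|_{H_D}^2\ge c^{-1}$.

Let $\pi$ be the $H$--orthogonal projection onto $p^*\sG$, and set
\[
 y(L):=\int_{\{L\}\times S^1\times D}\log\frac{\det H|_\sG}{\det H_D|_\sG}.
\]
Then $|y|\lesssim\log L$.
Since the slopes agree, the Chern--Weil formula gives
\[
 y''(L)=2\int_{\{L\}\times S^1\times D}|\delbar\pi|_H^2+O(e^{-\delta L/2})\ge c^{-1}e^{-cN(L)}-ce^{-\delta L/2}.
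\]
If $N(L)=o(\log L)$, then $y''\ge1/L$ for large $L$, so $y'\to\infty$.
This contradicts $|y|\lesssim\log L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_JW}]
Extend $\sE$ by Proposition~\ref{Prop_Compactification} and give it trivial weights.
Sufficiency follows from Theorems~\ref{Thm_Main} and~\ref{Thm_Dichotomy}(1).
Conversely, take a metric as in the statement and normalise its determinant.
It still has $L^2_{\rm loc}$ curvature, and $\Lambda F$ is bounded.
So local sections are bounded near $S$ by \cite[Theorem 2]{BS}.
The metric is thus adapted, with $N(L)$ bounded, and the same two theorems apply.
\end{proof}

\section{Recovering the parabolic structure}

\begin{proof}[Proof of Theorem~\ref{Thm_Converse}]\steps
By elliptic regularity for Yang--Mills connections, all covariant derivatives of $F:=F_H$ are bounded on the end.
So $\iota_{\del_\theta}F\to0$ uniformly.
As $F$ has type $(1,1)$, also $\iota_{\del_\ell}F\to0$.
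Let $\mathcal H$ be the holonomy around the circles $S^1$, regarded as a section of $\mathrm{End}\,E$.
It is parallel along the circles, and $|\nabla\mathcal H|\le\oint|\iota_{\del_\theta}F|$.
Thus $\nabla\mathcal H$ lies in $L^2$ and tends to zero.

\begin{step}
The spectrum of $\mathcal H$ converges as $\ell\to\infty$.
\end{step}

Its oscillation over $\del V_L$ tends to zero, so we may regard it as a curve in $\mathrm{Sym}^rS^1$.
Among the limit points of this curve choose one, $u$, with the largest number of distinct eigenvalues.
While the spectrum stays in a small closed ball $\mathcal N$ around $u$, it splits into clusters.
Let $\pi_j$ be the corresponding spectral projections, of rank $r_j$, and let $\xi_j$ be the sum of the arguments in the $j$--th cluster.
Then $|\nabla\pi_j|\lesssim|\nabla\mathcal H|$ and
\[
 \del_\ell\xi_j=\pm\oint\tr(\pi_j\,iF_{\ell\theta})\,\rd\theta.
\]

The equation $K_H=0$ gives $iF_{\ell\theta}=\frac1ri\Lambda F_{\det H}-i\Lambda_DF+O(e^{-\delta\ell})$.
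By the Gauss equation for the smooth subbundle $E_j:=\operatorname{im}\pi_j$ over $D$,
\[
 \int_D\tr(\pi_j\,iF_{\ell\theta})=\frac{2\pi}{(n-2)!}\Bigl(\frac{r_j}{r}\deg_DE-\deg_DE_j\Bigr)+O\Bigl(e^{-\delta\ell}+\int_D|\nabla\mathcal H|^2\Bigr).
\]
The left-hand side and the error tend to zero.
The class $c_1(E_j)$ is integral and has a uniformly bounded representative, so $\deg_DE_j$ takes finitely many values.
The first term on the right therefore vanishes for large $\ell$.
It follows that, while the spectrum is in $\mathcal N$, the derivative of $\int_D\xi_j$ is bounded by an integrable function of $\ell$.

Suppose that the spectrum does not converge to $u$.
Then, for small $\mathcal N$, it travels at arbitrarily late times from near $u$ to $\del\mathcal N$ within $\mathcal N$.
This produces a limit point $u'\in\del\mathcal N$ with the same $\xi_j$ as $u$.
By the choice of $u$, each cluster of $u'$ is a single eigenvalue.
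So $u'=u$, which is absurd.

\medskip
Write the limiting eigenvalues as $e^{2\pi ib_1},\dots,e^{2\pi ib_r}$ with $b_j\in[0,1)$, and set $\mathbf b:=\diag(b_j)$.
Fix $\epsilon_0$ less than a quarter of the smallest gap in $\{b_j\}+\Z$, and let $0<\epsilon\le\epsilon_0$.
Use holomorphic coordinates $(w,z)$ near a point of $D$.
Since $F$ is bounded, the holonomy around the circles with $z$ constant has the same limiting spectrum.

\begin{step}
There is a unitary frame $e_j$ over the end of the chart in which
\[
 \nabla_\ell+i\nabla_\theta=\del_\ell+i\del_\theta+\mathbf b+\mathfrak a\qquad\text{with}\qquad\mathfrak a\to0.
\]
In this frame, $\mathfrak a$ and the connection forms in the $z$--directions are bounded with all their $z$--derivatives.
\end{step}

Along the ray $z=0$, $\theta=0$, take a frame compatible with $\bigoplus E_j$ and parallel for $\sum\pi_j\nabla\pi_j$.
In this frame $\mathcal H=e^{2\pi i\xi(\ell)}$ with $\xi\to\mathbf b$ and $\xi'\to0$.
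Extend the frame around the circles by parallel transport, multiplied by $e^{-i\theta\xi}$.
Then extend it by parallel transport along rays in $z$.
The claims follow by integrating the bounds on $F$ along these paths.

\begin{step}
For $L\gg1$ there is a frame $\sigma_j$ over $\{\ell>L\}$, holomorphic in $w$, with dual frame $\sigma_j^*$, such that
\begin{equation}\label{Eq_Frames}
 |\sigma_j|+|\nabla_{\bar z}\sigma_j|\lesssim e^{(\epsilon-b_j)\ell}\qquad\text{and}\qquad|\sigma_j^*|\lesssim e^{(\epsilon+b_j)\ell}.
\end{equation}
\end{step}

For $t\in\R\setminus\Z$, the operator $\del_\ell+i\del_\theta+t$ on $\R\times S^1$ is inverted by convolution with an integrable kernel.
So $\del_\ell+i\del_\theta+\mathbf b-b_j$ has a bounded inverse on $e^{\epsilon(\ell-L)}L^\infty$.
Cut off $\mathfrak a$ so that it vanishes for $\ell\le L-1$.
A Neumann series then gives solutions of $(\nabla_\ell+i\nabla_\theta)\sigma_j=0$ on $\{\ell\geq L\}$ of the form
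\[
 \sigma_j=e^{-b_j(\ell-L)}(e_j+u_j)\qquad\text{with}\qquad|u_j|\le o(1)\,e^{\epsilon(\ell-L)}.
\]
Here $o(1)$ refers to $L\to\infty$.
The $u_j$ depend smoothly on $z$ as elements of the weighted space.
In the same way we obtain sections $\sigma^k=e^{b_k(\ell-L)}(e_k^*+u^k)$ of $E^*$.

The matrix $M_{kj}:=\sigma^k(\sigma_j)$ is holomorphic in $w$ and is $O(|w|^{b_j-b_k-2\epsilon})$.
So it extends across $w=0$, and $M_{kj}$ vanishes there if $b_k<b_j$.
It is close to the identity for $\ell=L$, and hence everywhere by the maximum principle.
Thus the $\sigma_j$ form a frame.
The matrix $M^{-1}$ has the same triangular form at $w=0$, which gives the bound on $\sigma_j^*=\sum_k(M^{-1})_{jk}\sigma^k$.

\begin{step}
We construct the extension.
\end{step}

Write $\nabla_{\bar z}\sigma_j=\sum_kB_{kj}\sigma_k$.
Since $F^{0,2}=0$, the matrix $B$ is holomorphic in $w$.
By \eqref{Eq_Frames} it extends across $w=0$, smoothly by Cauchy's formula, and $B_{kj}$ vanishes there if $b_k<b_j$.
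The frame $\sigma_j$ therefore extends $E$ to a holomorphic bundle across $D$.
Over $D$, the $\sigma_j$ with $b_j\ge\alpha$ span a holomorphic subbundle.
This defines the parabolic structure.

Let $\alpha$ be one of the $b_j$.
By \eqref{Eq_Frames}, a holomorphic section of $E$ extends to a section of $\sE^\alpha$ exactly if it is locally $O(e^{(\epsilon_0-\alpha)\ell})$.
This description depends neither on the chart nor on $\epsilon$.
So the local extensions glue, and the required growth bounds hold for every $\epsilon>0$.
Near $S$ they follow from \cite[Theorem 2]{BS}.

By \eqref{Eq_Frames}, $\log\det H=-2\wt(\sE)\ell+o(\ell)$ in holomorphic frames of $\sE$.
Hence $\det\sE$ differs from the given extension of $\det E$ by a multiple of $D$, and $\det H$ is standard for $\sE$.
So $H$ is adapted.
Uniqueness follows from Proposition~\ref{Prop_Morphism}, and polystability from Theorem~\ref{Thm_Main}.
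\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Surfaces}]
Reflexive sheaves on surfaces are locally free.
The map is well-defined by Theorem~\ref{Thm_Main} and injective by Proposition~\ref{Prop_Morphism}.
A finite energy instanton has bounded curvature by Uhlenbeck's $\epsilon$--regularity theorem.
For a standard determinant, $\iota_{\del_\theta}\tr F$ decays exponentially.
So Theorem~\ref{Thm_Converse} gives surjectivity.
\end{proof}

\appendix
\section{Formulae for Chern connections}

The following identities go back to Donaldson \cite{D85} and Simpson \cite{S}.
Let $H=Pe^s$ with $\tr s=0$, and set $H_t:=Pe^{ts}$.
The $(1,1)$--form $\Gamma_t:=i\tr(\del_{H_t}s\wedge\delbar s)$ is non-negative, and $\Lambda\Gamma_t=|\del_{H_t}s|^2_{H_t}$.
Set $\Gamma:=\int_0^1\Lambda\Gamma_t\,\rd t$.

\begin{prop}
We have
\begin{equation}\label{Eq_DeltaS}
 \tr\bigl((K_H-K_P)s\bigr)=\tfrac14\Delta|s|^2+\Gamma
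\end{equation}
and, where $s\ne0$,
\begin{equation}\label{Eq_DeltaD}
 \Delta|s|\le2\tr\bigl((K_H-K_P)s\bigr)/|s|.
\end{equation}
If $K_H=0$ and $\zeta\ge0$ is smooth with compact support, then
\begin{equation}\label{Eq_Energy}
 \int\zeta|F_H^\circ|^2\lesssim\Bigl|\int\zeta\tr(F_P^\circ\wedge F_P^\circ)\wedge\omega^{n-2}\Bigr|+\int|\del\delbar\zeta|\bigl(|s||F_P^\circ|+\Gamma\bigr).
\end{equation}
\end{prop}

\begin{proof}
From $\frac{\rd}{\rd t}F_{H_t}=\delbar\del_{H_t}s$ we get
\[
 \frac{\rd}{\rd t}\,i\tr(sF_{H_t})=\frac i2\delbar\del|s|^2+\Gamma_t.
\]
Applying $\Lambda$ and integrating gives \eqref{Eq_DeltaS}.
Kato's inequality $\Lambda\Gamma_t\ge\frac12|\rd|s||^2$ then gives \eqref{Eq_DeltaD}.

By the Bianchi identity, $\frac{\rd}{\rd t}\tr(F_{H_t}^\circ\wedge F_{H_t}^\circ)=2\delbar\del\tr(sF_{H_t})$.
Hence
\[
 \tr(F_H^\circ\wedge F_H^\circ)-\tr(F_P^\circ\wedge F_P^\circ)=-2i\delbar\del\Bigl(i\tr(sF_P^\circ)+\int_0^1(1-t)\Gamma_t\,\rd t\Bigr).
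\]
If $K_H=0$, then $\tr(F_H^\circ\wedge F_H^\circ)\wedge\omega^{n-2}$ is a positive multiple of $|F_H^\circ|^2\,\mathrm{vol}$.
Integrating by parts proves \eqref{Eq_Energy}.
\end{proof}

\section{A polynomial interior estimate}

We need a version of the interior estimate of \cite{BS} with polynomial dependence on the $C^0$ bound.
It follows from a well-known computation of Calabi type.

\begin{prop}\label{Prop_Interior}
Let $B_t$ be a small ball of radius $t\le1$ in a K\"ahler manifold of bounded geometry.
Let $H$ be a metric on the trivial bundle over $B_t$ with $i\Lambda F_H=f\cdot\mathrm{id}$, where all derivatives of $f$ are bounded.
If $R^{-1}\le H\le R$, then $|\nabla^kH|\le c_k(R/t)^{A_k}$ on $B_{t/2}$.
\end{prop}

\begin{proof}
Set $T:=H^{-1}\del H$, so that $\delbar T=F_H$.
By the K\"ahler and Bianchi identities, $|\delbar^*\delbar T|\lesssim|\rd f|$.
Since $\Lambda F_H$ is central, the Bochner--Kodaira formula gives $|\nabla_H^*\nabla_HT|_H\lesssim1+|T|_H$.
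So $u:=(1+|T|_H^2)^{1/2}$ satisfies $\Delta u\lesssim u$.

Moreover, $\frac12\Delta\tr H\le f\tr H-R^{-1}|T|_H^2$.
Testing against a cut-off bounds the mean of $|T|_H^2$ over $B_{3t/4}$ by $cR^2/t^2$.
The mean value inequality gives $|T|_H\lesssim R/t$ on $B_{2t/3}$.

Now rescale a ball of radius comparable to $t/R$ to unit size, and make a constant change of frame so that $H=1$ at its centre.
Then $H$, $H^{-1}$ and $\nabla H$ are uniformly bounded.
Elliptic bootstrapping finishes the proof.
\end{proof}

\section{Compactification}\label{Sec_Compactification}

In \cite{JW} the end of $V$ is identified with $(1,\infty)\times S^1\times D$, and the projection to the cylinder is holomorphic.
The metric, the complex structure and the operator $\delbar_\sE$ converge exponentially, with all derivatives, to their product counterparts.
We scale the metric so that $S^1=\R/2\pi\Z$.
For the manifold, the following is contained in the work of Haskins, Hein and Nordstr\"om \cite{HHN}.

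\begin{prop}\label{Prop_Compactification}
Such a $V$ is ACyl in the sense of Definition~\ref{Def_ACyl}, and $\sE$ extends to $Z$ with restriction $\sE_D$.
The old and new identifications of the end differ by exponentially small terms.
\end{prop}

\begin{proof}
Take $\delta$ smaller than all the given rates.
Let $z$ be coordinates on a ball in $D$ over which $\sE_D$ is trivial.
For large $\ell$, the function $\varphi:=|z|^2+e^{-\delta\ell}$ satisfies
\[
 i\del\delbar\varphi\asymp\omega_D+e^{-\delta\ell}\,\rd\ell\wedge\rd\theta.
\]
A multiple of this form dominates the Ricci form, and also the curvature of an asymptotically translation-invariant metric on $\sE$.

The set $\{\ell>L,\ \varphi<1\}$ is weakly pseudoconvex.
Apply H\"ormander's $L^2$ estimate \cite[Chapter VIII, Section 6]{Dem} on it with the weight $e^{\delta\ell-A\varphi}$.
The right-hand sides $\delbar z^j$ and $\delbar e_k$, for a holomorphic frame $e_k$ of $\sE_D$, decay faster than $e^{-\delta\ell}$.
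So $z$ and the $e_k$ can be corrected to be holomorphic.
By interior estimates, the corrections are $O(e^{-\delta\ell/2})$ with all derivatives over a smaller ball.

Together with $w$, the corrected coordinates map the end of that ball biholomorphically onto a set containing the product of a punctured disc and a ball.
The transition functions of these charts and frames are bounded.
They therefore extend across $w=0$, where they agree with those of $D$ and $\sE_D$.
\end{proof}

\end{document}
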